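\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thm1}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathrm e}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Rub}{R_{\mathrm{ub}}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\I}{\mathfrak I}
\newcommand{\hot}{\mathbin{\hat\otimes}}

\begin{document}

\title{Heat operators and the $\gamma$-element of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kasparov's $\gamma$-element of a Gromov hyperbolic group is homotopic to the trivial representation through Fredholm modules on which the group acts by uniformly bounded operators. Property (T) rules out a unitary homotopy in general, and Lafforgue's homotopy has small exponential growth. The proof extends the wavelet and heat operator picture of Cuntz--Krieger algebras to groups with boundaries of any dimension. We construct wavelets with arbitrarily many vanishing moments and use the associated heat operators to deform the trivial representation into the regular one. This also gives a short new proof of the Baum--Connes conjecture with coefficients for hyperbolic groups.
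\end{abstract}

\maketitle

\section{Introduction}

Spectral noncommutative geometry is well adapted to groups of isometries, since they act unitarily on all Sobolev spaces. Hyperbolic dynamics is at the other extreme. A non-elementary hyperbolic group preserves neither a metric nor a probability measure on its boundary. One then has to measure how much the group distorts a given spectral geometry, and to control this distortion along the homotopies used in index theory.

In dimension zero, Gerontogiannis, Goffeng and Mesland \cite{GGM} gave an explicit spectral geometry for such dynamics. They represent the odd $K$-homology of Cuntz--Krieger algebras by means of the logarithmic Dirichlet Laplacian of \cite{GM}. This operator is diagonal in a basis of Haar wavelets, and its eigenvalues record the depth of a wavelet in the tree of finite words. The action of a free group on its boundary is one of their two running examples. Their motivation is to reach dynamics of positive dimension, where the Baum--Connes conjecture reduces index theory to proper isometric actions by a homotopy, but gives no spectral control of that homotopy.

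In this paper we construct wavelets and heat operators for all hyperbolic groups. We use them to show that the homotopy underlying the Baum--Connes conjecture can be carried out with bounded distortion.

\subsection{Background}
Let $\Gamma$ be a hyperbolic group and $R(\Gamma)=KK^\Gamma(\C,\C)$ its Kasparov ring. Kasparov and Skandalis \cite{KS} constructed the idempotent $\gamma\in R(\Gamma)$ which projects onto the part of equivariant $KK$-theory coming from proper actions. For free groups $\gamma=1$, by a homotopy of Julg and Valette \cite{JV} which is closely related to the representations of Pytlik and Szwarc \cite{PS}. Higson and Kasparov \cite{HK} proved $\gamma=1$ for all groups with the Haagerup property. On the other hand, $\gamma\neq1$ for infinite groups with property (T), and many hyperbolic groups are of this kind.

Julg proposed to get around property (T) by allowing uniformly bounded representations in the homotopy. This replaces $R(\Gamma)$ by a group $\Rub(\Gamma)$, and the identity $\gamma=1$ in $\Rub(\Gamma)$ implies the Baum--Connes conjecture with coefficients. We refer to \cite{GJV} for the history of this programme. For $\mathrm{Sp}(n,1)$ it relies on Cowling's representations \cite{Cow}, whose behaviour at the edge of the critical strip led to the weaker requirement of slow exponential growth, see \cite{JN}. The strongest result for general hyperbolic groups is of that weaker type. Lafforgue \cite{Laf} proved that for each $s>0$ there is a homotopy from $\gamma$ to $1$ along which $\|\pi(g)\|\le C_s\ee^{s|g|}$.

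Part of the difficulty lies in constructing uniformly bounded representations near the trivial one. Ozawa \cite{Oza} obtained the corresponding Schur multipliers and asked for the representations. Boucher and \v Spakula \cite{BS} obtained uniformly bounded representations on boundary Sobolev spaces of order less than one. Reaching the trivial representation requires order half the dimension of the boundary.

\subsection{Main results}
Our main result removes the growth from Lafforgue's theorem, and so carries out Julg's proposal in its original form for all hyperbolic groups.

\begin{thm1}\label{main}
For every hyperbolic group $\Gamma$ we have $\gamma=1$ in $\Rub(\Gamma)$. More precisely, there are a countably generated graded Hilbert $C[0,1]$-module $E$, a representation $\pi$ of $\Gamma$ by even adjointable operators on $E$, and an odd self-adjoint operator $T$ on $E$ such that
\[
\sup_{g\in\Gamma}\|\pi(g)\|<\infty,\qquad T^2-1\in\cK(E),\qquad [T,\pi(g)]\in\cK(E)\quad(g\in\Gamma).
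\]
The fibre at $0$ is the trivial representation on $\C$, and the fibre at $1$ is a unitary Fredholm module representing $\gamma$.
\end{thm1}

The analytic input is the following deformation. We write $\lambda$ for the regular representation and $\cQ(E)$ for the algebra of adjointable operators modulo compact ones.

\begin{thm1}\label{deform}
Let $\Gamma$ be a non-elementary hyperbolic group. There is a uniformly bounded representation $\pi=(\pi_t)_{t\in[0,1]}$ by adjointable operators on a countably generated Hilbert $C[0,1]$-module $\mathcal E$ with the following properties.
\begin{enumerate}
\item $\pi_1$ is similar to $\lambda$, and $\pi_0$ is an orthogonal sum $1\oplus\pi_W$.
\item There is a unital $*$-homomorphism $\tau:C(\partial\Gamma)\to\cQ(\mathcal E)$ which is covariant for $\pi$.
\item Some tensor power $\pi_W^{\otimes n}$ is similar to a unitary representation weakly contained in $\lambda$.
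\end{enumerate}
\end{thm1}

The representations $\pi_t$ arise by conjugating twisted translations with the heat operators of a wavelet system. For this we need wavelets with many vanishing moments, and hence a notion of polynomial on $\Gamma$. In Section \ref{sec:wave} we find H\"older functions whose translates span a finite-dimensional space on each shadow. They play the role of linear coordinates. Parts (1) and (2) of Theorem \ref{deform} then follow from Taylor's formula and Schur's test in Section \ref{sec:heat}, and part (3) is proved in Section \ref{sec:temp}.

The passage to Theorem \ref{main} in Section \ref{sec:gamma} differs from the earlier approaches, which deform an entire Rips or de Rham type complex. We deform only functions. The remaining term $\pi_W$ is made tempered by taking powers in $\Rub(\Gamma)$, and further powers show that the resulting class is fixed by $\gamma$.

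Theorem \ref{main} implies Lafforgue's theorem that hyperbolic groups satisfy the Baum--Connes conjecture with coefficients. Our proof does not use his construction. It does use the existence of $\gamma$ and Tu's theorem on amenable groupoids. We make no attempt to estimate $\sup_g\|\pi(g)\|$.

\subsection*{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\Gamma$ and on the parameters fixed so far. In particular, $C$ never depends on group elements or on the time $t$. For operators on a Hilbert module, $S\equiv S'$ means that $S-S'$ is compact. For a function $f$ on $\Gamma$ we put $x\cdot f=f(x^{-1}\,\cdot\,)$.

\section{Preliminaries}

We collect the facts on hyperbolic groups and Fredholm modules that will be needed. Elementary hyperbolic groups are amenable, so Theorem \ref{main} holds for them by \cite{HK}. From now on $\Gamma$ is non-elementary.

\subsection{Hyperbolic groups}
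Fix a finite symmetric generating set $S$, with word metric $d$, length $|g|=d(e,g)$ and closed balls $B(z,r)$. Fix $\kappa\ge1$ with $\#B(z,r)\le\ee^{\kappa r}$. The Gromov product
\[
(x|y)_z=\tfrac12\big(d(x,z)+d(y,z)-d(x,y)\big)
\]
is $1$-Lipschitz in each variable, and $(x|y)_z+(x|z)_y=d(y,z)$. By hyperbolicity \cite{GH} there is an integer $\delta\ge1$ with the following properties.
\begin{enumerate}
\item[(H1)] $(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta$ for all $x,y,z,w$.
\item[(H2)] If $p,q$ lie on geodesics $[z,x]$, $[z,y]$ and $d(z,p)=d(z,q)\le(x|y)_z$, then $d(p,q)\le\delta$.
\item[(H3)] For every geodesic $x_0,\dots,x_n$ and every $z$ there is $i_0\in\{0,\dots,n\}$ such that $d(z,x_i)$ differs from $(x_0|x_n)_z+|i-i_0|$ by at most $\delta$ for all $i$.
\end{enumerate}
By (H3), a point $z$ with $(x|y)_z\le j$ is within $j+\delta$ of any given geodesic $[x,y]$, and a geodesic meets each sphere in boundedly many points. Hence, uniformly in $x,y,w$ and $n$,
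\begin{equation}\label{count}
\#\{z:(x|y)_z\le j,\ d(z,w)=n\}\lesssim(1+j)\ee^{\kappa j}\le\ee^{2\kappa j}.
\end{equation}

The \emph{shadows} of $z$ seen from $o$ are the sets $\Sh_c(o,z)=\{y:(o|y)_z\le c\}$. They replace the cylinder sets of a topological Markov chain. The next lemma is Cannon's argument for the finiteness of cone types \cite{Can}.

\begin{lemma}\label{cannon}
Let $r>c+2\delta$ be an integer. If $d(o,\cdot)-d(o',\cdot)$ is constant on $B(z,r)$, then it is constant on $\Sh_c(o,z)$, and $\Sh_c(o,z)=\Sh_c(o',z)$. In particular, for fixed $c$ and $z$ there are finitely many shadows.
\end{lemma}

\begin{proof}
If $d(o,z)<r$, then $o$ is a local minimum of $d(o',\cdot)$, so $o=o'$. Otherwise the point of $[z,o]$ at distance $r$ from $z$ also lies on a geodesic $[z,o']$, so $(o|o')_z\ge r$. For $y\in\Sh_c(o,z)$, (H1) gives $(o'|y)_z\le c+\delta$. Thus geodesics from $o$ and $o'$ to $y$ meet $B(z,r)$. Consequently $d(o,y)=\min_{u\in B(z,r)}(d(o,u)+d(u,y))$, and the same holds for $o'$. This proves the first claim and one inclusion of shadows. The other follows by symmetry.
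\end{proof}

\subsection{Uniformly bounded Fredholm modules}
Let $B$ be $\C$ or the algebra of continuous functions on a compact interval. All Hilbert modules are countably generated.

\begin{definition}
A \emph{cycle} over $B$ is a triple $(E,\pi,T)$, where $E$ is a graded Hilbert $B$-module, $\pi$ is a representation of $\Gamma$ by even invertible elements of $\cL(E)$ with $\sup_g\|\pi(g)\|<\infty$, and $T\in\cL(E)$ is odd and self-adjoint with $T^2\equiv1$ and $T\pi(g)\equiv\pi(g)T$. It is \emph{unitary} if $\pi$ is. A cycle over $C[0,1]$ is a \emph{homotopy} between its end fibres. The set of homotopy classes of cycles over $\C$ is $\Rub(\Gamma)$.
\end{definition}

Unitary cycles and unitary homotopies define $R(\Gamma)$. Since $T$ is self-adjoint, it also commutes with $\pi(g)^*$ modulo compact operators. So cycles with bound $c$ are Kasparov cycles for the universal $C^*$-algebra of a representation bounded by $c$, and $\Rub(\Gamma)$ is a group. Our homotopies are in particular homotopies in the sense of \cite{GJV,Laf}.

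We recall the product of two cycles $(E_i,\pi_i,T_i)$ over $B$. Let $\mathfrak B_i\subset\cL(E_i)$ be a separable $C^*$-algebra containing $\cK(E_i)$, $\pi_i(\Gamma)$, $T_i$ and the grading. Kasparov's technical theorem \cite{Kas} gives an even operator $0\le M\le1$ on $E_1\hot_BE_2$ such that
\begin{equation}\label{tech}
M(k_1\otimes b_2)\equiv0,\qquad(1-M)(b_1\otimes k_2)\equiv0,\qquad[M,b_1\otimes b_2]\equiv0
\end{equation}
for all $k_i\in\cK(E_i)$ and $b_i\in\mathfrak B_i$. A \emph{product} is a cycle $(E_1\hot_BE_2,\pi_1\otimes\pi_2,T)$ with
\[
T\equiv M^{1/2}(T_1\hot1)+(1-M)^{1/2}(1\hot T_2).
\]
The conditions \eqref{tech} are convex in $M$ and pass to fibres. Hence the product is well defined on $\Rub(\Gamma)$. It has the trivial representation $1$ as a unit and is compatible with the Kasparov product on $R(\Gamma)$.

\begin{remark}\label{polar}
Suppose that $(E,\pi,T)$ satisfies all conditions for a cycle except $T=T^*$, and that $\pi$ is unitary modulo compact operators. The commutant of $\pi(\Gamma)$ in $\cQ(E)$ is then a $C^*$-algebra. So the unitary part of the image of $T$ in $\cQ(E)$ commutes with $\pi(\Gamma)$. It is odd, and it is self-adjoint because $T^2\equiv1$. Any odd self-adjoint lift defines a cycle, which we call a \emph{normalisation}.
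\end{remark}

The group $\Gamma$ acts amenably on $\overline\Gamma=\Gamma\cup\partial\Gamma$, see \cite[Section 5.3]{BO}. By \cite{Hig} it also acts amenably on the compact space $Y=\operatorname{Prob}(\overline\Gamma)$. Thus $C(\partial\Gamma)\rtimes\Gamma$ and $C(Y)\rtimes\Gamma$ are nuclear and agree with the reduced crossed products. The pull-back of $\gamma$ to the amenable groupoid $Y\rtimes\Gamma$ is the $\gamma$-element of that groupoid, and it equals $1$ by Tu's theorem \cite{Tu}. This gives the only property of $\gamma$ that we use.

\begin{thm}[\cite{KS,Tu}]\label{tu}
If $x$ lies in the image of the restriction map
\[
K^0(C(Y)\rtimes\Gamma)=KK^\Gamma(C(Y),\C)\to R(\Gamma),
\]
then $\gamma x=x$.
\end{thm}

\section{Wavelets on hyperbolic groups}\label{sec:wave}

In this section we construct a substitute for the Haar wavelets of \cite{GGM}. We begin with the functions that serve as coordinates. Call a pair of subsets $\Omega^-,\Omega^+\subset\Gamma$ \emph{separated} if $(x|y)_e$ is bounded on $\Omega^-\times\Omega^+$. This condition does not depend on the base point $e$.

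\begin{definition}
A function $f:\Gamma\to\mathbb R$ is \emph{tame} if
\begin{enumerate}
\item[(T1)] for some $\varepsilon>0$ we have $|f(y)-f(y')|\lesssim\ee^{-\varepsilon|y|}$ whenever $d(y,y')=1$;
\item[(T2)] for each separated pair, the restrictions to $\Omega^+$ of the functions $x\cdot f$, $x\in\Omega^-$, span a finite-dimensional space.
\end{enumerate}
\end{definition}

Summing (T1) along geodesics shows that tame functions are bounded.

\subsection{A Markov chain towards the base point}
We use a version of Mineyev's flow \cite{Min}. Put $L=2\delta$ and fix $o\in\Gamma$. We call $d(o,y)$ the \emph{level} of $y$. For $y\neq o$, let $n(y)$ be the largest multiple of $L$ strictly below $d(o,y)$. Let $N_o(y)$ be the set of points of level $n(y)$ which are within $\delta$ of a point of level $n(y)$ on some geodesic $[o,y]$. Note that $N_o(y)\subset B(y,3\delta)$.

Consider the Markov chain which moves from $y$ to a uniformly chosen point of $N_o(y)$ and ends at $o$. Let $p^o_v(y)$ be the probability that the chain started at $y$ visits $v$, the starting point counting as a visit. Then $g\cdot p^o_v=p^{go}_{gv}$.

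\begin{prop}\label{flow}
\begin{enumerate}
\item If $p^o_v(y)\neq0$, then $v$ is within $3\delta$ of the point of the same level on any geodesic $[o,y]$. In particular, $p_v^o$ is supported in $\Sh_{3\delta}(o,v)$.
\item The set $\mathcal P=\{p^o_e:o\in\Gamma\}$ is finite and consists of tame functions.
\end{enumerate}
\end{prop}

\begin{proof}
Call $y,y'\ne o$ \emph{companions} if $n(y)=n(y')\le(y|y')_o$. By (H2), the sets $N_o(y)$ and $N_o(y')$ then intersect, and their union has diameter at most $3\delta$. As $3\delta/2\le L$, any two points of this union are again companions, unless they equal $o$. Every $y\neq o$ is its own companion, and one possible trajectory follows a given geodesic $[o,y]$. This proves (1).

Let $d(y,y')=1$. Either $y,y'$ are companions, or one of them is a possible successor of the other. Run the two chains independently, level by level, until they meet, and together afterwards. At each step from a pair of companions they meet with probability at least $\ee^{-6\kappa\delta}$. Thus $|p_v^o(y)-p_v^o(y')|$ decays exponentially in $d(o,y)-d(o,v)$. Together with (1), this gives $\varepsilon>0$ such that, for all $o$ and $v$,
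\begin{equation}\label{holder}
|p^o_v(y)-p^o_v(y')|\lesssim\ee^{-\varepsilon d(v,y)}.
\end{equation}

Now fix $c,a\ge0$. For $y\in\Sh_c(o,e)$, stop the chain when its level is first at most $d(o,e)+a$, and let $q^o_u(y)$ be the probability that it stops at $u$. Put $q^o_u=0$ outside $\Sh_c(o,e)$. We claim that only finitely many functions $q^o_u$ occur as $o$ and $u$ vary.

Indeed, a geodesic $[o,y]$ passes within $c+\delta$ of $e$. By (1) there is $c'$, depending only on $c$ and $a$, such that the chain stops in $B(e,c')$ and the $3\delta$-balls around its earlier positions lie in $\Sh_{c'}(o,e)$. A transition depends only on the restriction of $d(o,\cdot)$ to such a ball, up to an additive constant in $L\mathbb Z$. By Lemma \ref{cannon}, $q_u^o$ is therefore determined by $u$, by $d(o,e)$ modulo $L$, and by the restriction of $d(o,\cdot)-d(o,e)$ to a fixed ball. This proves the claim.

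For $c=3\delta$ and $a=0$ we have $q^o_e=p^o_e$, so $\mathcal P$ is finite. To prove (T2), suppose that $(x|y)_e\le c_0$ on $\Omega^-\times\Omega^+$, and take $c=c_0+3\delta$ and $a=2c$. If $x\in\Omega^-$, $y\in\Omega^+$ and $p^o_x(y)\ne0$, then
\[
d(o,x)+|x|+|y|\le d(o,x)+d(x,y)+2c_0\le d(o,y)+2c.
\]
Hence $y\in\Sh_c(o,e)$ and $d(o,x)\le d(o,e)+a$. By the Markov property, the restriction of $p_x^o$ to $\Omega^+$ is either zero or equal to that of $\sum_up^o_x(u)q^o_u$. The claim now gives (T2).
\end{proof}

\subsection{A tame length function}
Differences of word distances need not satisfy (T1). We replace $d$ by a kernel with the regularity of the Mineyev--Yu metric \cite{MY} which also satisfies (T2). Put
\[
\omega_w(x,y)=\sum_{\substack{d(w,u)=d(w,v)=8\delta\\ d(u,v)\ge8\delta}}p^w_u(x)\,p^w_v(y),\qquad
\rho(x,y)=2\kappa\sum_{w\in\Gamma}\omega_w(x,y),
\]
and $b_g=\rho(e,\cdot)-\rho(g,\cdot)$.

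\begin{prop}\label{length}
\begin{enumerate}
\item The kernel $\rho\ge0$ is finite, symmetric, $\Gamma$-invariant, Lipschitz in each variable and zero on the diagonal.
\item For each $c$ there is $C$ such that $\rho(x,y)-\rho(x,w)\ge2\kappa\,d(w,y)-C$ whenever $(x|y)_w\le c$.
\item The functions $b_s$, $s\in S$, are tame.
\end{enumerate}
\end{prop}

\begin{proof}
We have $0\le\omega_w\le1$. Suppose $(x|y)_w\ge8\delta$. By (H2) and Proposition \ref{flow}(1), the points $u,v$ visited at level $8\delta$ satisfy $d(u,v)\le7\delta$, so $\omega_w(x,y)=0$. With \eqref{count} and \eqref{holder} this gives (1). Suppose instead that $w$ lies on $[x,y]$, at distance at least $8\delta$ from both ends. Then $d(u,v)\ge10\delta$, so $\omega_w(x,y)=1$. Hence
\begin{equation}\label{lower}
\rho(x,y)\ge2\kappa\,(d(x,y)-16\delta).
\end{equation}

Let $d(x,x')=d(y,y')=1$. By \eqref{holder}, the double difference of $\omega_w$ at these points is $\lesssim\ee^{-\varepsilon d(w,x)-\varepsilon d(w,y)}$. It is non-zero for $\lesssim1+d(x,y)$ points $w$. Therefore
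\begin{equation}\label{double}
|\rho(x,y)-\rho(x',y)-\rho(x,y')+\rho(x',y')|\lesssim(1+d(x,y))\,\ee^{-\varepsilon d(x,y)}.
\end{equation}
This proves (T1) for $b_s$. In (2) we may assume $w\in[x,y]$, by (H3) and (1). Summing \eqref{double} over pairs of edges of $[x,w]$ and $[w,y]$ shows that $\rho(x,y)-\rho(x,w)-\rho(w,y)$ is bounded. Now (2) follows from \eqref{lower}.

Since $x\cdot b_s=\rho(x,\cdot)-\rho(xs,\cdot)$, it remains to show that the matrix $\rho$ has finite rank on every separated pair. Let $(x|y)_e\le c$ on $\Omega^-\times\Omega^+$, and let $Z$ be the set of $w$ with $(w|y)_e\le c+\delta$ for all $y\in\Omega^+$. By Proposition \ref{flow}(2), the functions $p^w_v$ with $w\in Z$ and $d(w,v)=8\delta$ span a finite-dimensional space on $\Omega^+$. Such a space is closed under pointwise limits, so $\sum_{w\in Z}\omega_w$ has finite rank on $\Omega^-\times\Omega^+$. For $w\notin Z$, (H1) gives $(w|x)_e\le c+\delta$ for all $x\in\Omega^-$. The same argument with the variables exchanged applies to $\sum_{w\notin Z}\omega_w$.
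\end{proof}

\subsection{The wavelet system}
Let $\cF=\mathcal P\cup\{b_s:s\in S\}$. We call the elements of $x\cdot\cF$ the \emph{coordinates at $x$}. From now on, $\varepsilon\in(0,1]$ is an exponent for which (T1) holds on the finite set $\cF$. It is important that $\varepsilon$ does not depend on the integer $k$ below.

\begin{thm}\label{wavelets}
Let $k\ge1$. There are a radius $R$, a set $\I$ with a map $\alpha\mapsto v_\alpha\in\Gamma$ whose fibres have bounded size, functions $\psi_\alpha$ on $\Gamma$ and linear functionals $\varphi_\alpha$ on $\C^\Gamma$, such that the following hold.
\begin{enumerate}
\item[(W1)] Every $F\in\C^\Gamma$ has the pointwise finite expansion $F=F(e)+\sum_\alpha\varphi_\alpha(F)\psi_\alpha$.
\item[(W2)] $\psi_\alpha$ is supported in $\Sh_{3\delta}(e,v_\alpha)$. It is a polynomial of degree at most $k+1$, with uniformly bounded coefficients, in the coordinates at points of $B(v_\alpha,R)$.
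\item[(W3)] $|\varphi_\alpha(F)|\lesssim\max_{B(v_\alpha,R)}|F|$.
\item[(W4)] $\varphi_\alpha$ annihilates the constants and all polynomials of degree at most $k$ in the coordinates at points $x$ with $(x|e)_{v_\alpha}>7\delta$.
\end{enumerate}
\end{thm}

\begin{proof}
For $v\ne e$ put
\[
\Omega^+_v=\Sh_{3\delta}(e,v),\qquad\Omega^-_v=\{x:(x|y)_v\le4\delta\text{ for all }y\in\Omega_v^+\}.
\]
Let $Q_v$ be the space of polynomials of degree at most $k$ in the coordinates at points of $\Omega_v^-$. By (T2), its restriction to $\Omega_v^+$ is finite-dimensional. Choose points $y_1=v,y_2,\dots,y_N$ in $\Omega_v^+$ whose evaluations form a basis of the dual of this restriction. Choose $q_i\in Q_v$ with $q_i(y_i)=1$ and $q_i(y_j)=0$ for $j\ne i$. Set
\[
\Pi_vF=\sum_iF(y_i)q_i,\qquad\Pi_eF=F(e).
\]
Then $(\Pi_vF)(v)=F(v)$ for all $F$, and $\Pi_vF=F$ on $\Omega^+_v$ for $F\in Q_v$. By Lemma \ref{cannon} there are finitely many sets $v^{-1}\Omega_v^+$. We make the above choices once for each of them and translate.

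For $v\neq e$ define
\[
A_vF=p^e_v\cdot\Big(\Pi_vF-\frac1{\#N_e(v)}\sum_{v'\in N_e(v)}\Pi_{v'}F\Big).
\]
If $y=X_0,X_1,\dots,X_m=e$ is the chain started at $y$, then
\[
F(y)-F(e)=\mathbb E\sum_{j<m}(\Pi_{X_j}F-\Pi_{X_{j+1}}F)(y)=\sum_{v\neq e}(A_vF)(y).
\]
Because only finitely many choices were made, there is $R$ with the following property. Let $V$ be the finite-dimensional space of polynomials of degree at most $k+1$ in the coordinates at points of $B(e,R)$, with a fixed inner product. Then $A_vF$ lies in $v\cdot V$ and has norm $\lesssim\max_{B(v,R)}|F|$. Let $(\psi_\alpha)_{v_\alpha=v}$ be an orthonormal basis of the range of $A_v$, and let $\varphi_\alpha(F)$ be the coefficients of $A_vF$ in this basis. This gives (W1)--(W3).

Suppose $(x|e)_v>7\delta$ and $u\in\{v\}\cup N_e(v)$. Then $(x|e)_u>4\delta$. So $u\neq e$, and $x\in\Omega_u^-$ by (H1). Moreover, $p_v^e(y)\ne0$ implies $p_u^e(y)\ne0$, so $p_v^e$ is supported in $\Sh_{3\delta}(e,u)$. Thus for $F$ as in (W4), each $\Pi_uF$ agrees with $F$ on the support of $p_v^e$. Hence $A_vF=0$.
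\end{proof}

\begin{example}\label{free}
For a free group with its standard generators no averaging is needed. One can take $\rho=d$, let $\psi_v$ be the indicator function of the words beginning with $v$, and put $\varphi_v(F)=F(v)-F(v')$, where $v'$ is $v$ without its last letter. On the boundary the $\psi_v$ are the indicator functions of cylinder sets, from which the Haar wavelets of \cite{GGM} are obtained by orthogonalisation.
\end{example}

\section{Heat operators and the deformation}\label{sec:heat}

We now prove parts (1) and (2) of Theorem \ref{deform}. Fix $k$ with $k\varepsilon\ge4\kappa$ and a wavelet system as in Theorem \ref{wavelets}. Let $\I_+=\I\cup\{\varnothing\}$ with $v_\varnothing=e$, and write $(\xi_\alpha)$ for the standard basis of $\ell^2(\I_+)$. The counterpart of the logarithmic Laplacian of \cite{GGM} is the operator on wavelet coefficients
\[
\Delta\xi_\alpha=\rho(e,v_\alpha)\,\xi_\alpha.
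\]
For $0<t\le1$, the group acts on $\C^\Gamma$ by the twisted translations $\sigma_t(g)F=\ee^{tb_g}\,(g\cdot F)$. We include the constant term of (W1) in the wavelet system by setting
\[
\varphi_\varnothing(F)=t^{1/2}F(e),\qquad\psi_\varnothing=t^{-1/2}.
\]
Conjugating the matrix of $\sigma_t(g)$ with the heat operator $\ee^{-t\Delta}$ gives
\begin{equation}\label{Phi}
\Phi_t(g)_{\alpha\beta}=\ee^{-t\rho(e,v_\alpha)}\,\varphi_\alpha(\sigma_t(g)\psi_\beta)\,\ee^{t\rho(e,v_\beta)},\qquad\alpha,\beta\in\I_+.
\end{equation}
Each row is supported in a finite set independent of $t$. By (W1),
\begin{equation}\label{mult}
\Phi_t(gg')=\Phi_t(g)\Phi_t(g').
\end{equation}
In the setting of Example \ref{free}, these are the representations of \cite{PS} up to the weight at $\varnothing$.

\subsection{Matrix estimates}
The next proposition is an almost diagonal estimate in the sense of Frazier and Jawerth \cite{FJ}. The entries decay quickly except near a geodesic from $e$ to $g$. There, slow decay suffices because a geodesic has linear growth. Put $R'=R+3\delta$ and
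\[
\mathcal N_g=\{w:(e|g)_w\le2R'+\delta\}.
\]

\begin{prop}\label{entries}
Write $z=v_\alpha$, $w=gv_\beta$, $n=d(z,w)$ and $h=(e|g)_z$. For $\alpha,\beta\in\I$,
\begin{equation}\label{est1}
|\Phi_t(g)_{\alpha\beta}|\lesssim\ee^{-4\kappa n}+1_{\mathcal N_g}(w)\big(\ee^{-\varepsilon n}+t\ee^{-tn}\big)\ee^{-4\kappa h}.
\end{equation}
If exactly one of $\alpha,\beta$ equals $\varnothing$, then
\begin{equation}\label{est2}
|\Phi_t(g)_{\alpha\beta}|\lesssim1_{\mathcal N_g}(w)\,t^{1/2}\ee^{-tn}\ee^{-4\kappa h}.
\end{equation}
Finally, $\Phi_t(g)_{\varnothing\varnothing}=\ee^{-t\rho(e,g)}$.
\end{prop}

\begin{proof}
By invariance of $\rho$,
\begin{equation}\label{split}
\Phi_t(g)_{\alpha\beta}=\ee^{-t(\rho(g,z)-\rho(g,w))}\,\varphi_\alpha(F),\qquad F=\ee^{t(b_g-b_g(z))}\,(g\cdot\psi_\beta).
\end{equation}
Let $\alpha,\beta\in\I$. By (W2) and (W3) the entry vanishes unless $(g|z)_w\le R'$, which we now assume. By Proposition \ref{length}(2), the first factor in \eqref{split} is $\lesssim\ee^{-tn}$.

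By (W2), $g\cdot\psi_\beta=P(f_1,\dots,f_N)$ for coordinates $f_j$ at points of $B(w,R)$. Also, $b_g$ is a sum of coordinates, one at each point $x_i$, $i<|g|$, of a geodesic $e=x_0,\dots,x_{|g|}=g$. On $B(z,R)$, (T1) and (H3) give
\[
|f_j-f_j(z)|\lesssim\ee^{-\varepsilon n},\qquad|b_g-b_g(z)|\lesssim\sum_i\ee^{-\varepsilon d(x_i,z)}\lesssim\ee^{-\varepsilon h}.
\]
Thus $F$ is a smooth function of the variables $t(b_g-b_g(z))$ and $f_j-f_j(z)$. On $B(z,R)$ these variables are $\lesssim\eta:=\ee^{-\varepsilon n}+t\ee^{-\varepsilon h}$, and the derivatives of order at most $k+1$ are uniformly bounded on the relevant range. Since $\varphi_\alpha$ annihilates constants, $|\varphi_\alpha(F)|\lesssim\eta$.

Put $m=\min\{n,h\}$. The triangle inequality gives $(x_i|e)_z\ge h$. Since $(w|g)_z\ge n-R'$, (H1) gives $(w|e)_z\ge m-R'-\delta$. Hence for $m>R+R'+8\delta$, every coordinate occurring in $F$ satisfies the condition in (W4). In that case $\varphi_\alpha$ annihilates the Taylor polynomial of degree $k$, so $|\varphi_\alpha(F)|\lesssim\eta^{k+1}$. As $\eta\le2\ee^{-\varepsilon m}$ and $k\varepsilon\ge4\kappa$, we obtain for all $m$
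\[
|\Phi_t(g)_{\alpha\beta}|\lesssim\ee^{-tn}(\ee^{-\varepsilon n}+t)\,\ee^{-4\kappa m}.
\]
If $n\le h$, this is bounded by the first term of \eqref{est1}. If $h<n$, then
\[
(e|z)_g=d(g,z)-h\ge d(g,w)-2R',\qquad(w|z)_g\ge d(g,w)-R'.
\]
By (H1), $(e|w)_g\ge d(g,w)-2R'-\delta$, which says that $w\in\mathcal N_g$. This proves \eqref{est1}.

If $\beta=\varnothing$ and $\alpha\in\I$, then $w=g$. The same argument with $P=1$, $\eta=t\ee^{-\varepsilon h}$ and $m=h$, multiplied by $t^{-1/2}$, gives \eqref{est2}. If $\alpha=\varnothing$ and $\beta\in\I$, then $z=e$ and $h=0$. Here $\varphi_\varnothing(F)=t^{1/2}(g\cdot\psi_\beta)(e)$ is $\lesssim t^{1/2}$ and vanishes unless $(e|g)_w\le3\delta$. So \eqref{est2} follows from \eqref{split}. The last formula is immediate.
\end{proof}

\subsection{The continuous field}
By \eqref{est2}, all entries extend continuously to $t=0$, and
\[
\Phi_0(g)=1\oplus\Phi(g)\quad\text{on}\quad\C\oplus\ell^2(\I),\qquad\Phi(g)_{\alpha\beta}=\varphi_\alpha(g\cdot\psi_\beta).
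\]
The identity \eqref{mult} and the estimates persist at $t=0$.

\begin{proof}[Proof of Theorem \ref{deform}, parts (1) and (2)]
We apply Schur's test to \eqref{est1}. The first term has bounded row and column sums by the choice of $\kappa$. For the second term, \eqref{count} bounds both the sum over $z$ and the sum over $w\in\mathcal N_g$ by a constant times
\[
\sum_{j\ge0}\ee^{-2\kappa j}\sum_{n\ge0}\big(\ee^{-\varepsilon n}+t\ee^{-tn}\big)\lesssim1.
\]
In the same way, the row and the column in \eqref{est2} have squared $\ell^2$-norm $\lesssim t\sum_n\ee^{-2tn}\lesssim1$. Hence
\[
\sup_{g\in\Gamma,\ t\in[0,1]}\|\Phi_t(g)\|<\infty.
\]

For fixed $g$ the set $\mathcal N_g$ is finite, so $n-h$ is bounded when $w\in\mathcal N_g$. Therefore
\begin{equation}\label{fixedg}
\sup_t|\Phi_t(g)_{\alpha\beta}|\le C_g\,\ee^{-4\kappa d(v_\alpha,gv_\beta)}.
\end{equation}
The entries are continuous in $t$, so $\Phi_\bullet(g)=(\Phi_t(g))_t$ is an adjointable operator on $C([0,1],\ell^2(\I_+))$. By \eqref{mult}, $\Phi_\bullet(e)$ is an idempotent. Let $\mathcal E$ be its range. The orthogonal projection $p$ onto $\mathcal E$ lies in the unital $C^*$-algebra generated by $\Phi_\bullet(e)$. Then $\pi(g)=\Phi_\bullet(g)|_{\mathcal E}$ is a uniformly bounded representation by adjointable operators. Its fibre at $0$ is $1\oplus\pi_W$, where $\pi_W$ is the restriction of $\Phi$ to $W=\Phi(e)\ell^2(\I)$.

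At $t=1$ consider the analysis and synthesis operators
\[
(\mathsf Af)_\alpha=\ee^{-\rho(e,v_\alpha)}\varphi_\alpha(\ee^{\rho(e,\cdot)}f),\qquad
\mathsf S\xi_\beta=\ee^{\rho(e,v_\beta)-\rho(e,\cdot)}\psi_\beta.
\]
By (W3) and Proposition \ref{length}(1), $\mathsf A:\ell^2(\Gamma)\to\ell^2(\I_+)$ is bounded. By (W2) and Proposition \ref{length}(2), $|\mathsf S\xi_\beta(y)|\lesssim\ee^{-2\kappa d(v_\beta,y)}$, so $\mathsf S$ is bounded too. We have $\mathsf{SA}=1$ by (W1), and $\Phi_1(g)=\mathsf A\lambda(g)\mathsf S$. Thus $\mathsf A$ is a similarity from $\lambda$ to $\pi_1$.

For $f\in C(\overline\Gamma)$ put $M_f\xi_\alpha=f(v_\alpha)\xi_\alpha$. The operator $M_{g\cdot f}\Phi_t(g)-\Phi_t(g)M_f$ has entries
\[
\big((g\cdot f)(v_\alpha)-(g\cdot f)(gv_\beta)\big)\,\Phi_t(g)_{\alpha\beta}.
\]
The first factor tends to zero as $v_\alpha\to\infty$ with $d(v_\alpha,gv_\beta)$ bounded. By \eqref{fixedg} and Schur's test, $M_{g\cdot f}\Phi_\bullet(g)\equiv\Phi_\bullet(g)M_f$. The case $g=e$ gives $pM_f\equiv M_fp$. Since $M_f$ is compact for $f\in C_0(\Gamma)$, the map $f\mapsto pM_fp$ induces the required $*$-homomorphism $\tau$.
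\end{proof}

\begin{remark}
The space $W$ consists of the functions on $\Gamma$ with square summable wavelet coefficients, modulo constants. It plays the role of the critical Sobolev space on which Nishikawa \cite{Nis} proved that $\mathrm{Sp}(n,1)$ acts by uniformly bounded operators.
\end{remark}

\section{Tensor powers}\label{sec:temp}

We turn to part (3) of Theorem \ref{deform}. For unitary representations, exponential decay of coefficients makes a tensor power tempered, see \cite{CHH}. Here we must also unitarise, so we estimate completely bounded norms.

For a kernel $K:\Gamma\times\Gamma\to\cL(H)$, let $\|K\|_{\rm S}$ be the infimum of $\sup_x\|A(x)\|\sup_y\|B(y)\|$ over all factorisations $K(x,y)=A(x)B(y)$ through a Hilbert space. For scalar kernels this is the Schur multiplier norm. For $\Psi:\Gamma\to\cL(H)$, let $\|\Psi\|_{\rm S}$ be the norm of the kernel $\Psi(x^{-1}y)$. It is finite for bounded multiplicative $\Psi$, and submultiplicative under tensor products.

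We call $\Psi$ \emph{tempered} if $\lambda(g)\mapsto\Psi(g)$ extends to a completely bounded map on $C^*_r(\Gamma)$, and write $\|\Psi\|_{\rm t}$ for its completely bounded norm. By Haagerup's similarity theorem \cite{Haa}, a representation is tempered exactly when it is similar to a unitary representation weakly contained in $\lambda$. Fell absorption takes the form
\begin{equation}\label{fell}
\|\Psi_1\otimes\Psi_2\|_{\rm t}\le\|\Psi_1\|_{\rm t}\,\|\Psi_2\|_{\rm S}.
\end{equation}
Indeed, if $\Psi_2(x^{-1}y)=A(x)B(y)$, then $\lambda(g)\otimes\Psi_2(g)=\tilde A(\lambda(g)\otimes1)\tilde B$ for the diagonal operators $\tilde A=(A(x^{-1}))_x$ and $\tilde B=(B(y^{-1}))_y$. It remains to apply the map $\lambda(g)\mapsto\Psi_1(g)$ to the first factor.

Let $\Phi^{(m)}(g)$ be the matrix which keeps only the entries of $\Phi(g)$ with $d(v_\alpha,gv_\beta)=m$. By \eqref{fixedg}, $\Phi(g)=\sum_m\Phi^{(m)}(g)$ in norm.

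\begin{lemma}\label{pieces}
There is $\eta>0$ such that $\|\Phi^{(m)}\|_{\rm t}\lesssim\ee^{\kappa m}$ and $\|\Phi^{(m)}\|_{\rm S}\lesssim\ee^{-\eta m}$.
\end{lemma}

\begin{proof}
For $u\in\Gamma$ define an isometry $V_u:\ell^2(\I)\to\ell^2(\Gamma)\otimes\ell^2(\I)$ by $V_u\xi_\alpha=1_{\{v_\alpha u\}}\otimes\xi_\alpha$. Then
\[
\Phi^{(m)}(g)=\sum_{|u|=m}V_u^*(\lambda(g)\otimes\Phi(g))V_e,
\]
and \eqref{fell} gives the first estimate.

For the second, let $f:\Gamma\to\mathbb R$ be $\varepsilon/2$-Lipschitz and put
\[
K^f(x,y)_{\alpha\beta}=\ee^{f(xv_\alpha)-f(yv_\beta)}\,\Phi(x^{-1}y)_{\alpha\beta}.
\]
At $t=0$, the bound \eqref{est1} still passes Schur's test after multiplication by $\ee^{\varepsilon n/2}$. So $\|K^f(x,y)\|\lesssim1$, uniformly in $f,x,y$. By \eqref{mult}, $K^f(x,y)=K^f(x,e)K^f(e,y)$.

We choose $f$ at random. By \cite{BDS}, $\Gamma$ has a quasi-isometric embedding $(j_1,\dots,j_r)$ into a finite product of rooted binary trees. Write $D(z,w)=\sum_id(j_iz,j_iw)$, so that $C^{-1}d-C\le D\le Cd$ for some $C$. Give the edges of the trees independent uniform signs and put $a=\varepsilon/(2C)$. Let $f(z)$ be $a$ times the sum of the signs on the paths from the roots to $j_1z,\dots,j_rz$. Then $f$ is $\varepsilon/2$-Lipschitz and
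\[
\mathbb E\,\ee^{f(z)-f(w)}=(\cosh a)^{D(z,w)}.
\]
Factorising through the $L^2$-space of the signs, with values in $\ell^2(\I)$, shows that $K=\mathbb EK^f$ satisfies $\|K\|_{\rm S}\lesssim1$. Moreover,
\[
\Phi^{(m)}(x^{-1}y)_{\alpha\beta}=\chi_m(xv_\alpha,yv_\beta)\,K(x,y)_{\alpha\beta},\qquad\chi_m=1_{\{d=m\}}(\cosh a)^{-D}.
\]
If $\chi_m(z,w)=\langle\zeta(z),\zeta'(w)\rangle$, with the inner product linear in its second variable, this kernel equals $U_x^*(K(x,y)\otimes1)U'_y$. Here $U_x\xi_\alpha=\xi_\alpha\otimes\zeta(xv_\alpha)$, and $U_y'$ is defined likewise from $\zeta'$. Hence $\|\Phi^{(m)}\|_{\rm S}\lesssim\|\chi_m\|_{\rm S}$.

Ozawa \cite[Theorem 1]{Oza} proved that $\|1_{\{d=m\}}\|_{\rm S}\lesssim m+1$ on every hyperbolic graph of bounded degree. Applied to the trees, this gives $\|1_{\{D=l\}}\|_{\rm S}\lesssim(l+1)^{2r}$. Applying it also to $\Gamma$, we find
\[
\|\chi_m\|_{\rm S}\lesssim(m+1)\sum_{l\ge m/C-C}(l+1)^{2r}(\cosh a)^{-l},
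\]
where $l$ runs over non-negative integers. This decays exponentially in $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}, part (3)]
In $\Phi^{(m_1)}\otimes\dots\otimes\Phi^{(m_n)}$, use the first estimate of Lemma \ref{pieces} on a factor with the smallest $m_i$ and the second on the others. With $M=\sum_im_i$, \eqref{fell} gives
\[
\|\Phi^{(m_1)}\otimes\dots\otimes\Phi^{(m_n)}\|_{\rm t}\le C^n\exp\Big(\frac{\kappa+\eta}{n}M-\eta M\Big).
\]
This is summable over $(m_1,\dots,m_n)$ when $n>1+\kappa/\eta$. So $\Phi^{\otimes n}$ is tempered, and hence so is its restriction $\pi_W^{\otimes n}$.
\end{proof}

\section{The $\gamma$-element}\label{sec:gamma}

We deduce Theorem \ref{main} from Theorem \ref{deform}. We first represent $1\in\Rub(\Gamma)$ by a unitary cycle on a multiple of $\lambda$, and then show that $\gamma$ fixes the class of that cycle.

\subsection{A tempered representative of the unit}
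The first lemma is the Day--Dixmier averaging argument, applied to the amenable action on $\partial\Gamma$.

\begin{lemma}\label{average}
Let $(\mathcal E,\pi,\tau)$ be as in Theorem \ref{deform}. There is a positive invertible $a\in\cL(\mathcal E)$ whose image in $\cQ(\mathcal E)$ commutes with $\tau(C(\partial\Gamma))$, such that $\pi(g)^*a\pi(g)\equiv a$ for all $g$.
\end{lemma}

\begin{proof}
Put $c=\sup_g\|\pi(g)\|$. By amenability there are finite partitions of unity $(\mu_n^x)_{x\in\Gamma}$ in $C(\partial\Gamma)$ such that $\|\sum_x|g\cdot\mu_n^x-\mu_n^{gx}|\|_\infty\to0$ for all $g$. By covariance, $\pi(x^{-1})^*\pi(x^{-1})$ commutes with the range of $\tau$ in $\cQ(\mathcal E)$. So the elements
\[
a_n=\sum_x\tau(\mu_n^x)\,\pi(x^{-1})^*\pi(x^{-1})\in\cQ(\mathcal E)
\]
commute with the range of $\tau$, lie between $c^{-2}$ and $c^2$, and satisfy $\pi(g)^*a_n\pi(g)-a_n\to0$. Lift them to $\cL(\mathcal E)$ with the same bounds.

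Let $\Lambda_1,\Lambda_2,\dots$ enumerate the maps $a\mapsto\pi(g)^*a\pi(g)-a$ and $a\mapsto[a,\tilde f]$, where $\tilde f$ runs over lifts of a dense sequence in the range of $\tau$. Write $\Lambda_j(a_n)=r_{jn}+k_{jn}$, with $k_{jn}$ compact and $\|r_{jn}\|\to0$ as $n\to\infty$. Choose a quasicentral approximate unit $0=u_0\le u_1\le\cdots$ of $\cK(\mathcal E)$ such that $d_n=(u_n-u_{n-1})^{1/2}$ satisfies
\[
\|d_nk_{jn}\|+\|\Lambda_j(d_na_nd_n)-d_n\Lambda_j(a_n)d_n\|\le2^{-n}\qquad(j<n).
\]
The series $a=\sum_nd_na_nd_n$ converges strictly, and $c^{-2}\le a\le c^2$. The series $\sum_nd_nr_{jn}d_n$ converges in norm. Hence each $\Lambda_j(a)$ is a norm convergent sum of compact operators.
\end{proof}

\begin{prop}\label{temprep}
The class $1\in\Rub(\Gamma)$ is represented by a unitary cycle of the form $\mathbf x=(\ell^2(\Gamma)\otimes H,\lambda\otimes1,T)$, with $H$ a graded Hilbert space.
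\end{prop}

\begin{proof}
Take $a$ as in Lemma \ref{average}. Its fibre at $0$ differs by a finite rank operator from its block diagonal part on $\C\oplus W$. Prolonging the field by the segment between these two operators, we may assume that the fibre at $0$ is block diagonal. Conjugate $\pi$ by $a^{1/2}$. The conclusions of Theorem \ref{deform} persist, and $\pi$ is now unitary modulo compact operators. So $\tau$ and $\pi$ define a unital $*$-homomorphism $\tau:A\to\cQ(\mathcal E)$, where $A=C(\partial\Gamma)\rtimes\Gamma$.

Put $B=C[0,1]$. Since $A$ is separable and nuclear, $\operatorname{Ext}(A,B)=KK^1(A,B)$, see \cite[Sections 15 and 17.6]{Bla}. Evaluation at $1$ is an isomorphism on this group. So $\tau$ and the constant family with value $\tau_1$ become unitarily equivalent after adding split extensions. Compress the implementing unitary by the images of $1\in A$. We obtain unital representations $\nu,\nu'$ of $A$ on Hilbert $B$-modules $F,F'$, and an operator
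\[
V:\mathcal E\oplus F\to(\mathcal E_1\otimes B)\oplus F'.
\]
Modulo compact operators, $V$ is unitary and intertwines $\pi\oplus\nu$ with $\pi_1\oplus\nu'$. It therefore defines a homotopy $\mathbf z$, with these two modules as even and odd parts.

The fibres of $\nu$ and $\nu'$ restrict to tempered representations of $\Gamma$, since $A$ is the reduced crossed product. So the representation in $\mathbf z_1$ is tempered. After a finite rank perturbation, $\mathbf z_0=1\oplus\mathbf z'$, where the representation in $\mathbf z'$ is the sum of $\pi_W$ and a tempered one. Thus
\[
1=[\mathbf z_1]-[\mathbf z']=[\mathbf y]
\]
for a cycle $\mathbf y$ whose representation is the sum of $\pi_W$ and a tempered one. Take $n$ as in Theorem \ref{deform}(3). By \eqref{fell}, the class $1=[\mathbf y]^n$ is represented by a cycle $(H',\pi',T')$ with $\pi'$ tempered.

We now unitarise this cycle. Let $a'$ be even, positive and invertible with $\pi'(g)^*a'\pi'(g)=a'$ for all $g$, and put $a''=a'+T'a'T'$. Then
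\[
a''T'\equiv T'a'',\qquad\pi'(g)^*a''\pi'(g)\equiv a''.
\]
Move linearly from $1$ to $a''$ and then from $a''$ to $a'$, conjugating $\pi'$ and $T'$ by the square root of this path. On the first segment the operator stays equal to $T'$ modulo compact operators, so we may keep $T'$. On the second the representation is unitary modulo compact operators, and we normalise as in Remark \ref{polar}. The homotopy ends at a unitary cycle for $C_r^*(\Gamma)$.

Finally, by Voiculescu's theorem, every class in $K^0(C^*_r(\Gamma))$ has a representative whose even and odd parts are infinite multiples of $\lambda$, see \cite[Section 8.4]{HR}.
\end{proof}

\subsection{Averaging over tensor factors}
The algebra $C(\overline\Gamma)$ acts covariantly on the cycle $\mathbf x$, but it need not commute with $T$ modulo compact operators. We improve the commutators by averaging over the factors of a tensor power. This is why the convex space $Y=\operatorname{Prob}(\overline\Gamma)$ appears.

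\begin{definition}
A \emph{position} on a unitary cycle $(E,\pi,T)$ is a unital, positive, equivariant map $\theta:C(\overline\Gamma)\to\cL(E)$ whose range consists of commuting even operators. Its \emph{defect} is
\[
\sup_{\|f\|\le1}\|[T,\theta(f)]\|_{\cQ(E)}\le2.
\]
A \emph{square} of $(E,\pi,T,\theta)$ is a product of the cycle with itself, formed with algebras $\mathfrak B_i$ containing the range of $\theta$, and equipped with the position $\frac12(\theta\otimes1+1\otimes\theta)$.
\end{definition}

A unital positive map $C(\overline\Gamma)\to C(Z)$ is the same as a continuous map $Z\to Y$. So a position extends to a covariant unital representation of $C(Y)$, whose image is generated by the range of $\theta$.

\begin{lemma}\label{square}
If a cycle with a position has defect $\epsilon$, then its squares have defect at most $\epsilon/\sqrt2$. Any two squares of such a cycle over $\C$ are joined by a homotopy with a position of defect at most $\epsilon/\sqrt2$.
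\end{lemma}

\begin{proof}
Put $C=[T,\theta(f)]$. Modulo compact operators, the corresponding commutator in a square is
\[
\tfrac12\big(M^{1/2}(C\hot1)+(1-M)^{1/2}(1\hot C)\big).
\]
By \eqref{tech}, its image in $\cQ$ does not change if we add a compact operator to $C$. The row $(M^{1/2},(1-M)^{1/2})$ has norm one, so this image has norm at most $\|C\|_{\cQ(E)}/\sqrt2$. For the second claim, interpolate linearly between the two choices of $M$.
\end{proof}

\begin{prop}\label{image}
For $\mathbf x$ as in Proposition \ref{temprep}, the class $[\mathbf x]\in R(\Gamma)$ lies in the image of $K^0(C(Y)\rtimes\Gamma)$.
\end{prop}

\begin{proof}
Give $\mathbf x$ the position $\theta$ defined by multiplication on $\ell^2(\Gamma)$.

\emph{Step 1: a unitary homotopy from $\mathbf x$ to a square of $\mathbf x$.}
Let $(E',\pi',T')$ be a uniformly bounded homotopy from $1$ to $\mathbf x$. The product of the constant cycle $\mathbf x$ with this homotopy lives on $\ell^2(\Gamma)\otimes H\hot E'$. It joins $\mathbf x$ to a product of $\mathbf x$ with itself. Consider the operator, diagonal over $\ell^2(\Gamma)$,
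\[
a=\big(1\otimes\pi'(x^{-1})^*\pi'(x^{-1})\big)_{x\in\Gamma}.
\]
It is positive and invertible, commutes with $\theta\otimes1$, and equals $1$ at both ends of the interval. Conjugation by $a^{1/2}$ makes $\lambda\otimes1\otimes\pi'$ unitary. After normalisation we have a unitary homotopy with position $\theta\otimes1$, whose end operators are unchanged up to compact perturbations. Prolong it linearly to remove these perturbations, to change the position at the end to $\frac12(\theta\otimes1+1\otimes\theta)$, and to change $M$ to that of a square. Call the result $\mathbf h_0$.

\emph{Step 2: iteration.}
Suppose that $\mathbf h_n$ is a unitary homotopy with a position of defect at most $2^{1-n/2}$, from a cycle $\mathbf x_n$ to a square $\mathbf x_{n+1}$ of $\mathbf x_n$. A square of $\mathbf h_n$ joins some square of $\mathbf x_n$ to a square of $\mathbf x_{n+1}$. By Lemma \ref{square} we can precede it by a homotopy starting at $\mathbf x_{n+1}$. This gives $\mathbf h_{n+1}$, with defect at most $2^{1-(n+1)/2}$.

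Place $\mathbf h_n$ over $[n,n+1]$. We obtain a Hilbert $C_0[0,\infty)$-module $E$ with a representation of $A_Y=C(Y)\rtimes\Gamma$, and an odd self-adjoint operator $T$. By functional calculus we may assume $\|T\|\le1$. Over each compact interval these data form a unitary cycle, and the fibre at $0$ represents $[\mathbf x]$.

Let $c_1,c_2,\dots$ enumerate the operators $\pi(g)$ and $\theta(f)$ on $E$, with $f$ in a countable dense subset of the unit ball. Over $[n-1,n+1]\cap[0,\infty)$, a quasicentral approximate unit provides an even compact operator $0\le u_n\le1$ with
\[
\|[u_n,c_j]\|+\|(1-u_n)[T,c_j]\|\lesssim2^{-n/2}\qquad(j\le n).
\]
Glue the $u_n$ to an operator $u$ by a partition of unity, and replace $T$ by $(1-u)T(1-u)$. This is a compact perturbation over each compact interval. Afterwards
\begin{equation}\label{asym}
\|[T_t,c_t]\|\to0\quad\text{as }t\to\infty,\qquad c\in A_Y.
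\end{equation}

\emph{Step 3: passing to the limit.}
Let $\mathfrak A\subset\cL(E)$ be the separable $C^*$-algebra generated by $\cK(E)$, the image of $A_Y$, the operator $T$ and the grading. Let $\mathfrak N$ be the ideal of elements of $\mathfrak A$ whose fibres tend to zero in norm at infinity. Let $\mathfrak J$ be the ideal generated by $\cK(E)$ and $1-T^2$. Elements of $\mathfrak J$ are compact over each compact interval, so $\mathfrak J\cap\mathfrak N=\cK(E)$.

By \eqref{asym}, $\mathfrak A/\mathfrak N$ is a quotient of the nuclear algebra $(C[-1,1]\rtimes\mathbb Z/2)\otimes A_Y$. Hence its ideal $\mathfrak J/\cK(E)$ is nuclear. By the Choi--Effros theorem, $q:\mathfrak J\to\mathfrak J/\cK(E)$ has a completely positive contractive section. All fibres of $E$ are non-zero, since they carry cycles of index one. So $\cK(E)$ is Morita equivalent to the contractible algebra $C_0[0,\infty)$. It follows that $q$ is a $KK$-equivalence.

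Grade the Hilbert module $\mathfrak J$ by left multiplication with the grading operator. Then $\pi$ and $T$ define a class $\tilde x\in KK(C^*(\Gamma),\mathfrak J)$. Evaluation $\mathrm{ev}_0:\mathfrak J\to\cK(E_0)$ maps $\tilde x$ to $[\mathbf x]$. The ideal $\mathfrak N$ acts as zero on $\mathfrak J/\cK(E)$, so $T$ commutes with $A_Y$ on this quotient. Thus $q_*\tilde x$ is the restriction of a class $z\in KK(A_Y,\mathfrak J/\cK(E))$. Consequently $[\mathbf x]$ is the restriction of $(\mathrm{ev}_0)_*q_*^{-1}z\in K^0(A_Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{image} and Theorem \ref{tu}, $\gamma[\mathbf x]=[\mathbf x]$ in $R(\Gamma)$. By Proposition \ref{temprep}, $[\mathbf x]=1$ in $\Rub(\Gamma)$. Therefore
\[
\gamma=\gamma\cdot1=\gamma[\mathbf x]=[\mathbf x]=1\qquad\text{in }\Rub(\Gamma).\qedhere
\]
\end{proof}

\end{document}
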